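\documentclass[11pt, reqno]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ax}{\mathcal{A}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Axisymmetric static black holes in anti-de Sitter space]{Axisymmetric static black holes in higher-dimensional anti-de Sitter space}
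\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every spacetime dimension $n+1\geq5$, an $\SO(n-1)$-invariant static vacuum solution with negative cosmological constant, standard asymptotics and non-degenerate horizons is anti-de Sitter space or a Schwarzschild--anti-de Sitter black hole. No assumption is made on the number, topology or surface gravity of the horizons. In particular, there are no static black hole binaries with this symmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent A Riemannian $n$-manifold $(M,g)$ with a function $V$ is \emph{static vacuum}, with negative cosmological constant, if
\begin{equation}\label{eq:static}
 \nabla^2V=V(\Ric+ng),\qquad \Delta V=nV.
\end{equation}
Where $V>0$, this says that the spacetime metric $-V^2\dd t^2+g$ is Einstein with constant $-n$. The components of $\{V=0\}$ are the \emph{horizons}. The basic examples are
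\begin{equation}\label{eq:model}
 g_m=\frac{\dd r^2}{V_m^2}+r^2g_{S^{n-1}},\qquad V_m=\sqrt{1+r^2-2mr^{2-n}}.
\end{equation}
They describe anti-de Sitter (AdS) space for $m=0$, and the Schwarzschild--AdS black hole for $m>0$, where $r$ ranges over the half-line beginning at the zero of $V_m$.

Whether these are the only solutions with their asymptotics is a long-standing problem (see, e.g., \cite{CS01,HW25}). The asymptotically flat counterpart was settled by Israel \cite{Isr67} and Bunting--Masood-ul-Alam \cite{BM87} for $n=3$, and in higher dimensions in \cite{Hwa98,GIS02}. For~\eqref{eq:static}, AdS space is known to be unique among solutions without horizons \cite{BGH84,Wan05,Qin04}. With horizons and $n\geq4$, Schwarzschild--AdS is known to be rigid under linear perturbations \cite{Kod04,CDK18}. To our knowledge, the nonlinear problem has remained open in these dimensions even for metrics that are invariant under the rotations about an axis.

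Our main theorem settles the axisymmetric problem for all $n\geq4$. The terms in the statement are made precise in Definition~\ref{def:triple}.

\begin{maintheorem}\label{thm:main}
Let $n\geq4$. Every axisymmetric, asymptotically AdS static triple $(M^n,g,V)$ is isometric to \eqref{eq:model} for some $m\geq0$.
\end{maintheorem}

The topology of $M$ is arbitrary, and so are the number of horizons and their surface gravities. Thus no string of two or more vacuum black holes along an axis can be in static equilibrium, and a single black hole cannot be elongated or flattened, whatever its size.

The proof of Theorem~\ref{thm:main} takes place on the two-dimensional orbit space. The Weyl tensor of $g$ has a single independent component $P$, and our aim is to show that it vanishes. If $b$ denotes the radius of the orbits, the weighted function
\[
 F=V^{\frac{n-3}{n-2}}\,b^{\,n-1}P
\]
tends to zero at the axis, at the horizons and at infinity. Away from the critical points of $V$, it satisfies an elliptic equation with a zeroth-order term of favourable sign (Lemma~\ref{lem:weyl-equation}). At the critical points of $V$ this equation is singular, but a gradient estimate for $b$ shows that $P$ is positive there. This gives $P\geq0$ (Proposition~\ref{prop:weyl-sign}).

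The maximum principle does not give the opposite inequality, and we obtain it from the boundary of the orbit space instead. A positive multiple of $P$ is the divergence of an explicit vector field (Lemma~\ref{lem:divergence}). The sign of $P$ yields two sharp ordinary differential inequalities, one along the axis and one along each horizon, which control the flux of this field. Their endpoint terms cancel in pairs where the axis meets a horizon, and the remaining terms cancel the flux at infinity. Hence the integral of the divergence is nonpositive, and $P\equiv0$.

Theorem~\ref{thm:main} also has a Riemannian form. If every horizon has surface gravity $2\pi/\beta$, then $V^2\dd\tau^2+g$, with $\tau\in\R/\beta\mathbb Z$, extends to a complete Einstein metric with conformal infinity $S^1_\beta\times S^{n-1}$. We call it a \emph{static filling}. The examples of Hawking--Page \cite{HP83} exhaust the axisymmetric ones.

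\begin{maincorollary}\label{cor:fillings}
Let $n\geq4$ and $\beta_0=2\pi/\sqrt{n(n-2)}$. The axisymmetric static fillings of $S^1_\beta\times S^{n-1}$ are the hyperbolic metric on $S^1\times\R^n$, together with two, one or no Schwarzschild--AdS metrics on $\R^2\times S^{n-1}$, according as $\beta<\beta_0$, $\beta=\beta_0$ or $\beta>\beta_0$.
\end{maincorollary}

Section~\ref{sec:reduction} describes the orbit space and reduces \eqref{eq:static} to it. Section~\ref{sec:estimates} contains the two curvature estimates. The inequalities along the axis and the horizons are derived in Section~\ref{sec:boundary}, and the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:fillings} are completed in Section~\ref{sec:proof}.

\subsection{Related work}
For $n=3$, Harvie--Wang \cite{HW25} characterise, without symmetry, the Schwarzschild--AdS solution of least surface gravity. For a hyperbolic conformal infinity and nonpositive mass, uniqueness theorems are due to Chru\'sciel--Simon \cite{CS01}, Lee--Neves \cite{LN15} and Borghini \cite{Bor22}. Other conformal infinities bound many static black holes \cite{ACD05}, and charged static binaries have been found numerically \cite{BS24}. Symmetries of a conformal infinity need not extend to a filling \cite{Del26}, so the axial symmetry in Theorem~\ref{thm:main} is a hypothesis on the interior. We do not know how to remove it.

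The technique of applying both the maximum and the minimum principle to a Weyl eigenvalue, weighted by a power of the size of the orbits, is due to Broder--Lafuente \cite[\S2.2]{BL26} for closed toric Einstein four-manifolds; see also Li--Sun \cite{LS26}. Their identities rest on the self-dual decomposition. Lemma~\ref{lem:weyl-equation} is an analogue in arbitrary dimension, and we prove it directly. The use of divergence identities for static uniqueness goes back to Israel \cite{Isr67} and Robinson \cite{Rob77}.

\section{\texorpdfstring{$\SO(n-1)$-invariant}{SO(n-1)-invariant} static metrics}\label{sec:reduction}

Throughout, $n\geq4$, $\ell:=n-2\geq2$, and $\G:=\SO(\ell+1)$.

\subsection{Static triples and their orbit spaces}

\begin{definition}\label{def:triple}
A \emph{static triple} $(M,g,V)$ consists of a complete connected Riemannian $n$-manifold with compact, possibly empty, boundary, and a solution $V$ of \eqref{eq:static} which is positive in the interior and zero on $\partial M$. Both $g$ and $V$ are smooth up to $\partial M$.

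The triple is \emph{asymptotically AdS} if the complement of a compact set is identified with a region $\{r>r_0\}$ of the model $(g_0,V_0)$ in \eqref{eq:model}, in such a way that $g-g_0$ and $V/V_0-1$, together with their first two covariant derivatives, are $O(r^{-n})$ with respect to $g_0$.

It is \emph{axisymmetric} if $\G$ acts on $M$ by isometries preserving $V$, and the action on $\{r>r_0\}$ is the standard one.
\end{definition}

The decay rate is that of the family \eqref{eq:model}. It is also the rate given by the Fefferman--Graham expansion \cite{FG12} of a smoothly conformally compact solution with round conformal infinity. From now on we fix an axisymmetric, asymptotically AdS static triple.

By \eqref{eq:static}, $\nabla^2V=0$ along $\partial M$, and $\nabla V\neq0$ there by the Hopf lemma. Thus $\partial M$ is totally geodesic, and the \emph{surface gravity} $k:=|\nabla V|$ is a positive constant on each of its components.

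The principal orbits are spheres $S^\ell=\G/\SO(\ell)$, since this is so near infinity. The only closed subgroups of $\G$ containing $\SO(\ell)$ are $\SO(\ell)$, its normaliser, and $\G$. Every other orbit is therefore a projective space $\mathbb{RP}^\ell$ or a fixed point.

The group $\SO(\ell)$ acts irreducibly and nontrivially on the tangent space of $S^\ell$, and trivially on the normal space of a principal orbit. Near such an orbit, the metric is consequently a warped product
\begin{equation}\label{eq:warped}
 g=h+b^2g_{S^\ell},
\end{equation}
where $h$ is the induced metric on the fixed surface of $\SO(\ell)$, and $V$ and $b>0$ are functions on this surface. Near an orbit $\mathbb{RP}^\ell$, the same holds on a double cover, where we perform all local computations without further comment.

At a fixed point, each irreducible summand of the isotropy representation contains an $\SO(\ell)$-fixed vector, so it is a space of spherical harmonics. For dimension reasons, the representation is $\R^{\ell+1}\oplus\R$. Hence the fixed set $\Ax$, which we call the \emph{axis}, is a disjoint union of geodesics, and $b$ extends continuously by zero to $\Ax$. The axis meets $\partial M$ orthogonally in finitely many points, which we call \emph{poles}. The orbit space $\Sigma:=M/\G$ is a two-dimensional orbifold, bounded by $\Ax$ and $\partial M/\G$.

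\subsection{Reduction of the static equations}

\begin{notation}
Unless otherwise stated, derivatives, traces and norms are henceforth taken on $(\Sigma,h)$, and $K$ denotes the Gauss curvature of $h$. Where $V,b>0$, set
\[
 X:=\nabla\log V,\qquad Y:=\nabla\log b,\qquad A:=-\frac{\nabla^2V}{V},\qquad B:=-\frac{\nabla^2b}{b},
\]
and
\begin{equation}\label{eq:def-P}
 z:=-\langle X,Y\rangle,\qquad \kappa:=\frac{1-|\nabla b|^2}{b^2},\qquad P:=\ell\kappa+2z+n.
\end{equation}
We regard $A$ and $B$ as endomorphisms, and identify a scalar with the corresponding multiple of the identity.
\end{notation}

The sectional curvature of $g$ is $K$ on $T\Sigma$ and $\kappa$ on planes tangent to an orbit. It is $\langle Be,e\rangle$ on a plane spanned by a unit vector $e\in T\Sigma$ and an orbit direction. Thus $\Ric$ equals $K+\ell B$ on $T\Sigma$, and $\tr B+(\ell-1)\kappa$ on the orbits. The $g$-Hessian of $V$ equals $-VA$ on $T\Sigma$, and $-Vz$ on the orbits. Equations~\eqref{eq:static} therefore read
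\begin{align}
 \tr A+\ell z&=-n,\label{eq:time}\\
 \tr B+z+(\ell-1)\kappa&=-n,\label{eq:sphere}\\
 K+A+\ell B&=-n.\label{eq:base}
\end{align}

\begin{lemma}\label{lem:first-order}
Where $V,b>0$, we have
\begin{gather}
 K=z+\tfrac{\ell-1}2P,\qquad \tr B=\kappa+z-P,\label{eq:K}\\
 \nabla z=(A-z)Y+(B-z)X,\label{eq:grad-z}\\
 \nabla P+(\ell+1)PY=2(B-z)X.\label{eq:grad-P}
\end{gather}
\end{lemma}
\begin{proof}
The second identity in \eqref{eq:K} is \eqref{eq:sphere}. Taking the trace of \eqref{eq:base}, and using \eqref{eq:time} and \eqref{eq:sphere}, gives
\[
 2K=(\ell-1)n+2\ell z+\ell(\ell-1)\kappa=2z+(\ell-1)P.
\]
Since $\nabla X=-A-X\otimes X$ and $\nabla Y=-B-Y\otimes Y$, differentiating \eqref{eq:def-P} gives \eqref{eq:grad-z} and $\nabla\kappa=2(B-\kappa)Y$. Hence
\[
 \nabla P=2(A+\ell B-\ell\kappa-z)Y+2(B-z)X.
\]
By \eqref{eq:base} and \eqref{eq:K}, $A+\ell B-\ell\kappa-z=z-K-P=-\frac{\ell+1}2P$.
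\end{proof}

\begin{remark}
The Weyl tensor of a metric \eqref{eq:warped} is determined by its eigenvalue on $\Lambda^2T\Sigma$, which is $\frac{\ell-1}{\ell+1}(K+\kappa-\tr B)$. By \eqref{eq:K}, this eigenvalue equals $\frac{\ell-1}2P$.
\end{remark}

\subsection{Behaviour at the axis, the horizons and infinity}

\begin{lemma}\label{lem:boundary}
The functions $\kappa$, $z$ and $P$ extend continuously to $M$, and the following hold.
\begin{enumerate}
\item At infinity, $\kappa+1$, $z+1$ and $P$ are $O(r^{-n})$.
\item Near a point of $\Ax\setminus\partial M$, let $s$ be arclength along the axis and $\varrho$ the signed distance from it in the fixed surface of $\SO(\ell)$. Then $z$ and $P$ are smooth and even in $\varrho$, and
\[
 Y=\varrho^{-1}\partial_\varrho+O(\varrho),\qquad P=p(s)\varrho^2+O(\varrho^4)
\]
for a smooth function $p$. Along the axis,
\begin{equation}\label{eq:axis-V}
 V_{ss}=\bigl(n+(\ell+1)z\bigr)V.
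\end{equation}
\item Along $\partial M/\G$, with inward unit normal $\nu$ and with primes denoting derivatives with respect to arclength,
\begin{equation}\label{eq:horizon}
 \partial_\nu b=0,\qquad \kappa=\frac{1-b'^2}{b^2},\qquad -\frac{b''}{b}=\kappa-P.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
If $e_1,e_2$ are orthonormal and tangent to an orbit, then $\kappa$ is the sectional curvature of $e_1\wedge e_2$, and $z=-n-\Ric(e_1,e_1)$. As a point approaches $\Ax$, these vectors become normal to $\Ax$, and $\G$ acts transitively on normal lines and on normal planes. This proves continuity. The same formulas and the decay of $g-g_0$ give~(1).

In (2), $V$ is even in $\varrho$, while $b$ extends to a smooth odd function with $b=\varrho+O(\varrho^3)$. This gives the expansion of $Y$. It also shows that $\langle\nabla V,\nabla b\rangle$ is odd, and that $1-|\nabla b|^2$ is even and vanishes at $\varrho=0$. Thus $z$, $\kappa$ and $P$ are smooth and even. In \eqref{eq:grad-P}, the terms $\nabla P$ and $(B-z)X$ are bounded while $|Y|\to\infty$, so $P=0$ on the axis. Finally, on the axis $z=-V_{\varrho\varrho}/V$ and $\tr A=z-V_{ss}/V$. Equation~\eqref{eq:time} then gives \eqref{eq:axis-V}.

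In (3), $\partial_\nu b/b$ is a principal curvature of $\partial M$, so it vanishes. This gives the formula for $\kappa$. Along $\partial M$ we have $\nabla V=k\nu$ and $\nabla^2V=0$, so l'H\^opital's rule yields
\[
 z=-\lim\frac{\langle\nabla V,\nabla b\rangle}{Vb}=\langle B\nu,\nu\rangle.
\]
Since $\partial M/\G$ is geodesic, $-b''/b=\tr B-z$, which equals $\kappa-P$ by \eqref{eq:K}.
\end{proof}

\section{Curvature estimates}\label{sec:estimates}

The aim of this section is to prove that $P\geq0$. We first bound $\kappa$ from below, in order to control $P$ at the critical points of $V$.

\subsection{A gradient estimate for the orbit radius}

\begin{proposition}\label{prop:kappa}
We have $\kappa\geq-1$ on $M$.
\end{proposition}
\begin{proof}
Set $f:=\log(Vb^\ell)$ and $\mathbf L:=\Delta+\langle\nabla f,\nabla\,\cdot\,\rangle$, so that $\nabla f=X+\ell Y$. Equations~\eqref{eq:sphere} and~\eqref{eq:base} give
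\[
 \mathbf Lb=\frac{\ell-1}{b}+nb+\frac{|\nabla b|^2}{b},\qquad K-\nabla^2f=-n+X\otimes X+\ell\,Y\otimes Y.
\]
Substituting these into the weighted Bochner formula
\[
 \tfrac12\mathbf L|\nabla b|^2=|\nabla^2b|^2+\langle\nabla b,\nabla\mathbf Lb\rangle+\langle(K-\nabla^2f)\nabla b,\nabla b\rangle,
\]
and using $|\nabla b|^2=1-b^2\kappa$, we obtain
\[
 \tfrac12\mathbf L|\nabla b|^2-\langle Y,\nabla|\nabla b|^2\rangle
 =b^2\bigl(|B|^2+z^2+(\ell-1)\kappa^2\bigr)-(\ell-1)\kappa.
\]
The left-hand side of \eqref{eq:sphere} is a sum of $n$ numbers: the two eigenvalues of $B$, the number $z$, and $\ell-1$ copies of $\kappa$. By Cauchy--Schwarz,
\[
 |B|^2+z^2+(\ell-1)\kappa^2\geq n.
\]
Moreover, $\frac12\mathbf L(b^2)-\langle Y,\nabla b^2\rangle=\ell-1+nb^2$. The function
\[
 u:=1+b^2-|\nabla b|^2=b^2(\kappa+1)
\]
therefore satisfies
\begin{equation}\label{eq:u}
 \Delta u+\langle X+(\ell-2)Y,\nabla u\rangle\leq\frac{2(\ell-1)}{b^2}\,u.
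\end{equation}

By Lemma~\ref{lem:boundary}, $u$ is continuous, vanishes on $\Ax$, and is $O(r^{2-n})$ at infinity. If $u$ is negative somewhere, it attains a negative minimum at a point $x\notin\Ax$. By \eqref{eq:u}, $x$ is not an interior point, so $x\in\partial M$.

Since $\partial_\nu b$ vanishes along the geodesic $\partial M/\G$, so does $\partial_\nu u$. Thus $\nabla u(x)=0$, and hence $\nabla^2u(x)\geq0$. Along the normal geodesic at $x$, l'H\^opital's rule gives $\langle X,\nabla u\rangle\to\nabla^2u(\nu,\nu)$. The left-hand side of \eqref{eq:u} then has a nonnegative limit at $x$, while the right-hand side has a negative one. This contradiction proves that $u\geq0$.
\end{proof}

In view of \eqref{eq:def-P}, Proposition~\ref{prop:kappa} has two consequences:
\begin{alignat}{2}
 P&\geq2&\qquad&\text{at critical points of $V$ outside $\Ax$},\label{eq:critical}\\
 z&\leq-1&&\text{wherever $P=0$, in particular on $\Ax$}.\label{eq:z-negative}
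\end{alignat}

\subsection{The sign of the Weyl eigenvalue}

Set
\[
 w:=V^{(\ell-1)/\ell}\,b^{\ell+1},\qquad F:=wP,\qquad S:=\tr A-z-A.
\]

\begin{lemma}\label{lem:weyl-equation}
Where $V,b>0$, we have
\begin{gather}
 SX=\frac{\ell}{2w}\nabla F=\frac\ell2\Bigl(\nabla P+(\ell+1)PY+\frac{\ell-1}{\ell}PX\Bigr),\label{eq:SX}\\
 \langle\nabla z,X\rangle=nz(1+z)-\Bigl\langle SX,Y-\frac X\ell\Bigr\rangle-\frac{\ell-1}{2\ell}P|X|^2.\label{eq:zX}
\end{gather}
Where in addition $X\neq0$, there is a smooth vector field $Z$ such that
\begin{equation}\label{eq:F}
 \Delta F-\langle Z,\nabla F\rangle=\Bigl(1-\frac1{\ell^2}\Bigr)|X|^2F.
\end{equation}
\end{lemma}
\begin{proof}
Equations~\eqref{eq:time}, \eqref{eq:base} and~\eqref{eq:K} give
\begin{equation}\label{eq:S}
 \tr S=-n(1+z),\qquad A-z=\tr S-S,\qquad \ell(B-z)=S-\tfrac{\ell-1}2P.
\end{equation}
Inserting the last identity into \eqref{eq:grad-P} proves \eqref{eq:SX}. Inserting all three into \eqref{eq:grad-z}, and pairing with $X$, proves \eqref{eq:zX}.

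Now suppose that $X\neq0$. Every unit vector field $e$ on a surface satisfies
\[
 \dv\bigl(\nabla_ee-(\dv e)e\bigr)=K.
\]
For $e=X/|X|$, the field in parentheses is
\[
 \frac{\nabla_XX-(\dv X)X}{|X|^2}=\frac{(\tr A-A)X}{|X|^2}=\frac{SX+zX}{|X|^2}.
\]
Next, $\nabla X=-A-X\otimes X$ and \eqref{eq:S} give
\[
 \dv\frac{X}{|X|^2}=1+\frac{2\langle AX,X\rangle-|X|^2\tr A}{|X|^4}
 =1+\frac{\tr S}{|X|^2}-\frac{2\langle SX,X\rangle}{|X|^4}.
\]
We combine this with \eqref{eq:zX}. Since $nz(1+z)=-z\tr S$, the terms containing $\tr S$ cancel, leaving
\[
 \dv\frac{zX}{|X|^2}=z-\frac{\ell-1}{2\ell}P-\frac{\langle SX,Z_0\rangle}{|X|^2},
 \qquad Z_0:=Y-\frac X\ell+\frac{2zX}{|X|^2}.
\]
Subtracting this from $K=z+\frac{\ell-1}2P$, we find
\[
 \dv\frac{SX}{|X|^2}=\frac{\ell^2-1}{2\ell}P+\frac{\langle SX,Z_0\rangle}{|X|^2}.
\]
Substituting $SX=\ell\nabla F/(2w)$ gives \eqref{eq:F}, with $Z=Z_0+\nabla\log(w|X|^2)$.
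\end{proof}

\begin{proposition}\label{prop:weyl-sign}
We have $P\geq0$ on $M$.
\end{proposition}
\begin{proof}
Since $\ell\geq2$, the weight $w$ vanishes on $\Ax\cup\partial M$, and $w=O(r^{n-1/\ell})$ at infinity. By Lemma~\ref{lem:boundary}, $F$ is continuous, vanishes on $\Ax\cup\partial M$, and is $O(r^{-1/\ell})$. If $P$ is negative somewhere, then $F$ attains a negative minimum at a point where $V,b>0$. At this point $X\neq0$ by \eqref{eq:critical}, and \eqref{eq:F} gives $\Delta F<0$, a contradiction.
\end{proof}

\begin{remark}
By \eqref{eq:SX} and \eqref{eq:critical}, a critical point of $V$ outside the axis is a critical point of $F$ at which $F>0$. Since \eqref{eq:F} is singular there, the argument above does not exclude a positive maximum of $F$.
\end{remark}

\section{Boundary inequalities}\label{sec:boundary}

In this section we express a positive multiple of $P$ as a divergence, and estimate the resulting flux through each part of the boundary of $\Sigma$. Set
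\[
 q:=\ell+nb^2,\qquad J:=q^{-3/2}\Bigl(b\,\nabla V+\frac\ell2\,V\nabla b\Bigr).
\]

\subsection{A divergence identity}

\begin{lemma}\label{lem:divergence}
We have
\begin{equation}\label{eq:divergence}
 \dv J=\tfrac12Vb\,q^{-5/2}\bigl(\ell(\ell-1)+n^2b^2\bigr)P.
\end{equation}
The outward flux of $J$ through the curve $\{r=R\}\subset\Sigma$ is $R/\sqrt\ell+O(R^{1-n})$.
\end{lemma}
\begin{proof}
Put $J_0:=q^{3/2}J$. By \eqref{eq:time}, \eqref{eq:sphere} and \eqref{eq:def-P},
\begin{align*}
 \dv J_0&=Vb\Bigl(-\tr A-\frac\ell2\tr B-\frac n2z\Bigr)=\frac{Vb}2\bigl(3n+(\ell-1)P\bigr),\\
 \langle Y,J_0\rangle&=\frac{Vb}2\Bigl(\frac{\ell}{b^2}-\ell\kappa-2z\Bigr)=\frac{Vb}2\Bigl(\frac q{b^2}-P\Bigr).
\end{align*}
Since $\nabla q^{-3/2}=-3nb^2q^{-5/2}Y$, the terms without $P$ cancel in $\dv J$, and
\[
 \dv J=\tfrac12Vb\,q^{-5/2}\bigl((\ell-1)q+3nb^2\bigr)P.
\]
This is \eqref{eq:divergence}, because $\ell+2=n$.

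Let $N$ be the outward unit normal of $\{r=R\}$. Then
\[
 \langle J,N\rangle=Vb\,q^{-3/2}\Bigl(\frac{\partial_NV}{V}+\frac\ell2\,\frac{\partial_Nb}{b}\Bigr).
\]
For the model $(g_0,V_0)$, let $\theta\in[0,\pi]$ be the polar angle. We have $b=R\sin\theta$, $N=V_0\,\partial_r$, and the line element is $R\,\dd\theta$. The flux is therefore
\[
 \frac{R(\ell+nR^2)}2\int_0^\pi\frac{\sin\theta\,\dd\theta}{(\ell+nR^2\sin^2\theta)^{3/2}}=\frac R{\sqrt\ell}.
\]
For $(g,V)$, the quantities $V$, $b$, $q$, $\partial_NV/V$, $\partial_Nb/b$ and the line element differ from their model values by factors $1+O(R^{-n})$, uniformly in $\theta$. For $\partial_Nb/b$, this holds because it is a principal curvature of the sphere $\{r=R\}\subset M$. Since the model integrand is nonnegative, the flux changes by $O(R^{1-n})$.
\end{proof}

\subsection{The axis}

\begin{lemma}\label{lem:axis}
Along any arc of $\Ax$, parametrised by arclength $s$, the function $\Theta:=-V_s/z$ is continuous up to the poles, and satisfies $\Theta_s\leq V$ away from them.
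\end{lemma}
\begin{proof}
The function $\Theta$ is well defined and continuous by \eqref{eq:z-negative} and Lemma~\ref{lem:boundary}. In the notation of that lemma, Proposition~\ref{prop:weyl-sign} gives $p\geq0$, and \eqref{eq:SX} gives
\[
 SX=\tfrac12\ell(\ell+3)\,p\varrho\,\partial_\varrho+O(\varrho^2).
\]
Letting $\varrho\to0$ in \eqref{eq:zX}, we obtain
\[
 \frac{z_sV_s}{V}=nz(1+z)-\tfrac12\ell(\ell+3)p\leq nz(1+z).
\]
Together with \eqref{eq:axis-V}, this yields
\[
 \Theta_s=-\frac{V_{ss}}z+\frac{z_sV_s}{z^2}
 \leq\frac Vz\Bigl(-n-(\ell+1)z+n(1+z)\Bigr)=V.\qedhere
\]
\end{proof}

No monotonicity of $V$ along the axis is needed here. The lemma therefore also applies to an arc joining two horizons.

\subsection{The horizons}

Let $x$ be a pole. The curve $\partial M/\G$ leaves $x$ with $b=0$ and $b'=1$. Since $\partial M$ is compact, $b'$ has a first zero along it. Let $C_x$ be the arc from $x$ to this zero. The arcs belonging to different poles have disjoint interiors, since following $C_x$ in the direction of decreasing $b$ leads back to $x$.

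\begin{lemma}\label{lem:horizon}
For every pole $x$,
\[
 \int_{C_x}b\,q^{-3/2}\,\dd s\geq\frac1{2\sqrt\ell\,|z(x)|}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:horizon} and Proposition~\ref{prop:weyl-sign}, $\kappa'=-2(b'/b)P\leq0$ on $C_x$. Since $P(x)=0$, it follows that
\[
 n+\ell\kappa\leq n+\ell\kappa(x)=2|z(x)|\qquad\text{on }C_x.
\]
Using \eqref{eq:horizon} again, we compute
\begin{align*}
 -\Bigl(\frac{b'}{\sqrt q}\Bigr)'
 &=b\,q^{-3/2}\bigl((\kappa-P)q+n(1-\kappa b^2)\bigr)\\
 &=b\,q^{-3/2}\bigl(n+\ell\kappa-qP\bigr)\leq2|z(x)|\,b\,q^{-3/2}.
\end{align*}
The function $b'/\sqrt q$ equals $1/\sqrt\ell$ at $x$ and vanishes at the other end of $C_x$. Integrating proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We now add up the boundary inequalities.

\begin{proposition}\label{prop:vanishing}
We have $P\equiv0$.
\end{proposition}
\begin{proof}
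For large $R$, let $\Sigma_R$ and $\Ax_R$ be the compact sets obtained from $\Sigma$ and $\Ax$ by removing $\{r>R\}$. We apply the divergence theorem to $J$ on $\Sigma_R$. Equivalently, we apply it on $M$ to the invariant field $b^{-\ell}J$ outside a thin tube about $\Ax$, and let the tube shrink. In particular, orbits of type $\mathbb{RP}^\ell$ contribute no boundary term.

The outward component of $J$ is $-V/(2\sqrt\ell)$ along $\Ax$, and $-kb\,q^{-3/2}$ along $\partial M/\G$. By Lemma~\ref{lem:divergence},
\begin{equation}\label{eq:flux}
 \int_{\Sigma_R}\dv J=\frac R{\sqrt\ell}-\frac1{2\sqrt\ell}\int_{\Ax_R}V\,\dd s-\int_{\partial M/\G}kb\,q^{-3/2}\,\dd s+O(R^{1-n}).
\end{equation}

The set $\Ax_R$ is a compact one-manifold, whose boundary consists of the poles and the two axis points on $\{r=R\}$. By Lemma~\ref{lem:axis}, the integral of $V$ over each of its arcs is at least the sum, over the two endpoints, of the outward derivative of $V$ divided by $|z|$. This quotient is $-k(x)/|z(x)|$ at a pole $x$, and $R+O(R^{1-n})$ at a point of $\{r=R\}$. Closed components of $\Ax_R$ only increase the integral. Hence
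\[
 \int_{\Ax_R}V\,\dd s\geq2R-\sum_x\frac{k(x)}{|z(x)|}+O(R^{1-n}),
\]
where the sum runs over the poles. On the other hand, the integrand on $\partial M/\G$ is nonnegative, so Lemma~\ref{lem:horizon} gives
\[
 \int_{\partial M/\G}kb\,q^{-3/2}\,\dd s\geq\frac1{2\sqrt\ell}\sum_x\frac{k(x)}{|z(x)|}.
\]
When these two inequalities are inserted into \eqref{eq:flux}, the terms in $R$ and the sums over the poles both cancel. Thus
\[
 \limsup_{R\to\infty}\int_{\Sigma_R}\dv J\leq0.
\]
By \eqref{eq:divergence} and Proposition~\ref{prop:weyl-sign}, $\dv J$ is nonnegative, and is positive wherever $V$, $b$ and $P$ are. Hence $P\equiv0$.
\end{proof}

The metric $g$ is therefore locally conformally flat. Static metrics with this property were studied by Kobayashi \cite{Kob82} and Lafontaine \cite{Laf83}. We include the short argument that is needed here.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
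Since $P\equiv0$, Lemma~\ref{lem:first-order} gives $K=z$, $BX=zX$ and $\tr B=\kappa+z$. Consider a point where $V,b>0$ and $X\neq0$. Then $B$ has eigenvalue $\kappa$ on $X^\perp$. By \eqref{eq:base}, $A$ preserves the direction of $X$, and has eigenvalue $-n-z-\ell\kappa=z$ on $X^\perp$. By \eqref{eq:grad-z}, $\nabla z$ is parallel to $X$.

It follows that, along each regular level set of $V$ in $M$, the functions $|\nabla V|$, $z$ and $\kappa$ are locally constant, and the $g$-Hessian of $V$ restricts to $-zVg$. Planes tangent to the level set have sectional curvature $\kappa$, and planes containing $\nabla V$ have sectional curvature $z$. These statements extend to the axis by continuity.

The function $V$ is proper, and has no critical points on $\partial M$ or near infinity. Let $c_*$ be its largest critical value, with $c_*=0$ if there is none, and set $U:=\{V>c_*\}$. The level sets in $U$ are diffeomorphic to those near infinity, hence to $S^{n-1}$. They are umbilic, and have constant curvature by the Gauss equation, so they are round. Thus, on $U$,
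\[
 g=\dd s^2+\rho(s)^2g_{S^{n-1}},\qquad V=V(s),\qquad V'>0,
\]
with
\[
 \frac{\rho'}{\rho}=-\frac{zV}{V'},\qquad -\frac{\rho''}{\rho}=z,\qquad \frac{1-\rho'^2}{\rho^2}=\kappa.
\]
By \eqref{eq:z-negative}, $\rho'>0$. The first two identities then give $V=c\rho'$ for a constant $c>0$. Moreover,
\[
 \bigl(\rho^\ell(1+\rho^2-\rho'^2)\bigr)'=\rho^{\ell+1}\rho'P=0,
\]
so $\rho'^2=1+\rho^2-2m\rho^{2-n}$ for a constant $m$. Consequently,
\[
 \kappa=-1+2m\rho^{-n},\qquad |\nabla V|=c\,(\rho+\ell m\rho^{1-n}).
\]
Proposition~\ref{prop:kappa} gives $m\geq0$. At infinity, $|\nabla V|^2-V^2$ tends to $-c^2$ by these formulas, and to $-1$ by Definition~\ref{def:triple}. Hence $c=1$, and $U$ is isometric to the region $\{V_m>c_*\}$ of the model \eqref{eq:model}.

If $V$ has no critical points, its minimum is attained on $\partial M$, and $U$ is the interior of $M$. Since $V$ then takes values close to zero, $m>0$, and $M$ is the Schwarzschild--AdS exterior.

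Otherwise, let $x$ be a critical point with $V(x)=c_*>0$. Since $\Delta_gV=nV>0$, the point $x$ is not a local maximum, so it lies in $\overline U$. The formula for $|\nabla V|$ forces $m=0$ and $\rho\to0$ as $V\to c_*$. Thus $U$ is hyperbolic space minus a point, and $\overline U=U\cup\{x\}$. A small punctured ball about $x$ is connected, meets $U$ and avoids $\partial U$, so it lies in $U$. Therefore $\overline U$ is open and closed, and $(M,g,V)$ is AdS space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fillings}]
By Theorem~\ref{thm:main}, the filling comes from a member of \eqref{eq:model}. The case $m=0$ gives the hyperbolic metric on $S^1\times\R^n$, for every $\beta$. For $m>0$, the horizon radius $r_h$ determines $m$ and ranges over $(0,\infty)$, and the surface gravity is
\[
 k=\frac{nr_h^2+n-2}{2r_h}.
\]
This function of $r_h$ takes its minimum $\sqrt{n(n-2)}$ once and every larger value twice. The condition $k=2\pi/\beta$ gives the stated count.
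\end{proof}

\end{document}
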